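\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\MS}{\mathbb{S}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\nil}{nil}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[$\beta$-family congruences and Hecke nilpotence]{$\beta$-family congruences and the square root law for Hecke nilpotence}
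\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nicolas and Serre showed that the order of nilpotence of the Hecke operators on a modular form modulo $2$ of level one is comparable to the square root of its weight, provided the form is killed by $U$. We prove this law for every prime $p$ and every level prime to $p$. For $p=3$ and $5$ the upper bound had been predicted numerically by Medvedovsky and by Boylan and Swati. The lower bound comes from polar parts along the supersingular locus and the congruences attached to the divided $\beta$-family.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In \cite{NS1}, J.-L.~Nicolas and J-P.~Serre measured how quickly the Hecke operators annihilate a modular form modulo $2$ of level one. Let $g(f)$ be the least $g$ such that $f$ is killed by every product of $g$ operators $T_\ell$ with $\ell$ odd. They computed $g(\Delta^n)$ from the binary digits of $n$ and found that
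$$ \tfrac12\sqrt n < g(\Delta^n) < \tfrac32\sqrt n \qquad (n \text{ odd}). $$
They deduced that the Hecke algebra modulo $2$ is $\FF_2[[T_3,T_5]]$ \cite{NS2}.

The same quantity makes sense for any prime $p$ and any level $\Gamma_1(N)$ prime to $p$. Let $A$ be the completed algebra of Hecke operators away from $p$ acting on cusp forms modulo $p$, and let $\mf r$ be its radical. A form $f$ has a \emph{filtration} $w(f)$, the least weight in which it occurs, and an \emph{order of nilpotence}
$$ \nil(f) = \min\{ n : \mf r^n f = 0\}. $$
A.~Medvedovsky \cite{MedThesis}, \cite{Med} proved bounds $\nil(f) \ll w(f)^{\alpha}$ with $\alpha<1$ in level one for $p=2,3,5,7,13$. For $p=3$ her exponent is $\log_9 6\approx 0.815$. She reports in \cite{Med} that computations point to $\alpha=\frac12$ for $p=3$, and leaves this open. M.~Boylan and Swati \cite{BS} found numerical evidence for the same exponent at $p=3$ and $5$. To our knowledge it has not been proved for any odd prime.

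Our approach starts from an idea in stable homotopy theory. M.~Behrens \cite{Beh} attached a modular form $f_{i/j,k}$ to each element $\beta_{i/j,k}$ of the divided $\beta$-family of \cite{MRW}. Behrens and G.~Laures \cite{BL} showed that the $f$-invariant of this element is the fraction $f_{i/j,k}/p^kE_{p-1}^j$. Their point is that such a fraction should be read as a polar part along the supersingular locus. There, compatibility with isogenies becomes invariance under the Morava stabilizer group $\MS$. They study the invariant polar parts. We use the action of $\MS$ on all polar parts, and the $\beta$-family then supplies a periodicity which commutes with the Hecke operators.

We shall show that for all $p$ and $N$ there are constants $c,C>0$ such that every nonzero cusp form $f$ modulo $p$ with $Uf=0$ satisfies
$$ c\sqrt{w(f)} \le \nil(f) \le C\sqrt{w(f)} \qquad \text{(Theorem~\ref{thm:main})}. $$
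The upper bound holds without the condition $Uf=0$. The lower bound does not, since $f$ and $f^p$ have the same order of nilpotence. On the way we prove that $A$ is Noetherian and that $\dim A/\mf p=2$ for every associated prime $\mf p$ (Theorem~\ref{thm:dim}). The primes $2$ and $3$ and the Eisenstein components are included, and no Galois representations are used.

\begin{remark}
We claim no priority for the value of the dimension. The bound $\dim \ge 2$ for $p\ge5$ is due to Bella\"iche and Khare \cite{BK} and to Deo \cite{Deo}. The dimension of the $p$-adic Hecke algebra was determined by Zhang \cite{Zha} for $p>3$ and in \cite{OAI} for $p=2$. Truong \cite{Tru} has recently studied mod $p$ Hecke algebras through completed homology and the nilpotence method, and the cohomological Lemma~\ref{lem:betti} should be compared with that work. A comparison of the weight and nilpotence filtrations on divided congruences appears in \cite{Rus}.
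\end{remark}

\begin{remark}
Several other ingredients have older sources. Serre \cite{Ser96} related forms modulo the Hasse invariant to quaternions, and Howe \cite{Howe} extended this $p$-adically. Trading weight for level at $p$ also goes back to Serre \cite{Ser73}; see \cite{Gro} for level $p$. The dimension of Iwasawa modules is used in \cite{GN} and \cite{Pan} to bound Hecke algebras from below. Here it gives a bound from above.
\end{remark}

Section~\ref{sec:hecke} collects facts about $A$. Section~\ref{sec:upper} proves the upper bound by realizing forms of weight about $p^{2r}$ inside a modular curve of level $p^r$. In Section~\ref{sec:polar} we describe polar parts by a module over the Iwasawa algebra of $\MS$ and compute the dimension of $A$. The lower bound is proved in Section~\ref{sec:relation}, and Section~\ref{sec:examples} treats the powers of $\Delta$.

\section{The Hecke algebra}\label{sec:hecke}

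We recall here the standard theory of modular forms modulo $p$, following \cite{Katz73}, \cite{Katz77} and \cite[\S\S1--5]{Gro}. Put $\FF=\overline{\FF}_p$. Forms are taken in the sense of Katz, over $\FF$, and a level structure is an embedding $\alpha:\mu_N\to E$. We write $v_1$ for the Hasse invariant. It has weight $p-1$ and $q$-expansion $1$, and it vanishes, to first order, exactly at the supersingular points.

Fix a class $a\in\ZZ/(p-1)$. Let $S\subset\FF[[q]]$ be the union of the spaces of cusp forms of weights $k\equiv a$, which are nested by multiplication by $v_1$. For real $x$ put
$$ S_x=\{f\in S: w(f)\le x\}. $$
For an integer $k\equiv a$ this is the space of cusp forms of weight $k$. We have $\dim S_x=O(x)$. Since there are finitely many classes $a$, the constants below can be chosen independently of $a$.

Let $\mc H$ be the polynomial ring over $\ZZ$ on symbols $T_\ell$ for primes $\ell\ne p$ and $\langle\ell\rangle$ for primes $\ell\nmid Np$. It acts on $S$ by $\langle\ell\rangle f(E,\alpha)=f(E,\ell\alpha)$ and
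\begin{equation}\label{eq:hecke}
T_\ell f(E,\alpha)=\ell^{-1}\sum_{\phi}\phi^*f(E',\phi\alpha).
\end{equation}
The sum is over the isogenies $\phi:E\to E'$ of degree $\ell$ for which $\phi\alpha$ is injective. Thus $T_\ell$ is the operator usually called $U_\ell$ when $\ell\mid N$. Everything is defined over $\FF_p$, so the image $A_x$ of $\mc H$ in $\End(S_x)$ is a finite $\FF_p$-algebra. We set $A=\varprojlim A_x$ and let $\mf r$ be its Jacobson radical. For $p\nmid n$, the usual operator $T_n$ lies in $A$ and satisfies $a_1(T_nf)=a_n(f)$.

The operators $U(\sum a_nq^n)=\sum a_{pn}q^n$ and $V(\sum a_nq^n)=\sum a_nq^{pn}$ preserve $S$ and commute with $A$. With $\theta=q\,d/dq$ we have
$$ UV=1,\qquad 1-VU=\theta^{p-1},\qquad w(Vf)=p\,w(f),\qquad w(\theta f)\le w(f)+p+1, $$
and the last inequality is an equality if $p\nmid w(f)$. It follows that $w(U^if)\le w(f)/p^i+p+1$. Put
$$ K=\ker(U:S\to S),\qquad K_x=K\cap S_x,\qquad I_x=\mathrm{Ann}_A(K_x). $$
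For $f\in S_x$ and $s\ge1$ there is a decomposition
\begin{equation}\label{eq:decomp}
f=\sum_{i<s}V^if_i+V^sU^sf,\qquad f_i=(1-VU)U^if\in K_{x+p^2+p}.
\end{equation}

For a profinite $A$-module $M$, let $M^\vee$ be the space of continuous $\FF_p$-linear maps $M\to\FF$. Square brackets denote the submodule killed by an ideal.

\begin{lemma}\label{lem:dual}
The pairing $(T,f)\mapsto a_1(Tf)$ identifies $K$ with $A^\vee$. Hence $K[\mf b]=(A/\mf b)^\vee$ for each closed ideal $\mf b$, and $K_x=K[I_x]$.
\end{lemma}

\begin{proof}
By Pontryagin duality, applied to forms over $\FF_p$, it is enough to see that the pairing has no kernel on either side. If $f\in K$ pairs trivially with $A$, then $a_n(f)=0$ for $p\nmid n$, so $f=0$. If $T$ pairs trivially with $K$, the same argument gives $TK=0$. By \eqref{eq:decomp}, $Tf=V^sU^sTf$ for all $f\in S$ and all $s$. Since $Tf$ has no constant term, it is zero.
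\end{proof}

We say that a function $h(x)$ \emph{grows linearly} if there is $c>0$ with $h(x)\ge cx$ for all large $x$.

\begin{lemma}\label{lem:deplete}
Let $\mf b$ be a closed ideal of $A$ and let $T\in A$. If $\dim T(S_x[\mf b])$ grows linearly, then so does
$$ \dim_{\FF_p}\,(TA+\mf b+I_x)/(\mf b+I_x). $$
\end{lemma}

\begin{proof}
By \eqref{eq:decomp},
$$ \dim T(S_x[\mf b])\le s\dim T(K_{x+p^2+p}[\mf b])+\dim S_{x/p^s+p+1}. $$
For a large fixed $s$, the last term is eventually at most half of the left side. So $\dim T(K_x[\mf b])$ grows linearly. By Lemma~\ref{lem:dual} this is the dimension in the statement.
\end{proof}

\section{The curve $X$ and the upper bound}\label{sec:upper}

\begin{thm}\label{thm:upper}
There is a constant $C_1$ such that $\mf r^nS_x=0$ whenever $n\ge C_1\sqrt x$.
\end{thm}

The theorem will follow from two lemmas about one modular curve. Until its proof we assume $N\ge5$. Fix $r\ge2$ and put $m=2r$. Let $Y$ be the modular curve in characteristic zero which classifies quadruples $(E,\alpha,G,\iota)$. Here $G\subset E$ is cyclic of order $p^m$, and $\iota$ is an isomorphism of $\mu_p$ with $G[p]$. This curve is geometrically connected. Let $X$ be its compactification and $J$ the Jacobian of $X$.

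Isogenies of degree prime to $p$ transport $G$ and $\iota$. Therefore $\mc H$ acts by correspondences on $J$, on the differentials of $X$, and on the cohomology of $X$ and $Y$. The operator $\langle\ell\rangle$ changes only $\alpha$.

\subsection*{An integral model of $X$}

Let $W=W(\FF)$. Let $\mc Y_0$ be the moduli scheme over $W$ of triples $(E,\alpha,G)$, with $G$ cyclic of order $p^m$ in the sense of Drinfeld. We use the following results of Katz and Mazur \cite[5.1.1, 13.4.7]{KM}. The scheme $\mc Y_0$ is regular, and finite flat over $Y_1(N)_W$. Its special fiber has components $D_0,\dots,D_m$, which all pass through every supersingular point and meet nowhere else. At an ordinary point of $D_b$, the \'etale quotient of $G$ has order $p^b$. At a supersingular point the special fiber is the curve in $\mathrm{Spf}\,\FF[[y,z]]$ with equation
$$ (y^{p^m}-z)(y-z^{p^m})\prod_{0<b<m}\bigl(y^{p^{m-b-1}}-z^{p^{b-1}}\bigr)^{p-1}=0. $$
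The reduced components $D_0$, $D_1$ and $D_m$ are smooth, with local equations
$$ z=y^{p^m},\qquad z=y^{p^{m-2}},\qquad y=z^{p^m}. $$
So $D_0$ and $D_m$ have multiplicity one, $D_m$ is transverse to $D_0$ and to $D_1$, and $D_0$ meets $D_1$ with multiplicity $p^{m-2}$ at each supersingular point.

Let $G_1\subset G$ be the standard subgroup of order $p$ \cite[6.7]{KM}. It is multiplicative exactly on the complement of $D_m$. By \cite{TO}, its Cartier dual is locally $\Spec\mc O[\zeta]/(\zeta^p-\gamma\zeta)$, where $\gamma$ divides $p$, and the equations $\zeta^{p-1}=\gamma$ define a finite flat cover $\mc Y\to\mc Y_0$. The divisor of $\gamma$ is supported on $D_m$ and is bounded by that of $p$, so it equals $D_m$. As $D_m$ is smooth, $\mc Y$ is regular. Away from $D_m$ the cover is \'etale and classifies isomorphisms $\iota:\mu_p\to G_1$. In particular its generic fiber is $Y$.

By transversality, the preimages of $D_0$ and $D_1$ are smooth, and totally ramified over the supersingular points. They are therefore irreducible. They meet with multiplicity $(p-1)p^{m-2}$ at each supersingular point.

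By resolution of singularities for surfaces, $\mc Y$ is an open subscheme of a regular proper flat model $\mc X$ of $X$ over $W$. Let $Z_0$ and $Z_1$ be the closures in $\mc X$ of the two preimages. After blowing up points outside $\mc Y$, we may assume that $Z_0$ is smooth. Then $Z_0$ is the Igusa curve of level $p$, and it has multiplicity one in the special fiber $\mc X_s$.

\begin{lemma}\label{lem:lift}
If $T\in\mc H$ annihilates $H^1(X(\CC),\FF_p)$, then $T$ annihilates $S_k$ for every weight $k\le(p-1)p^{m-2}$.
\end{lemma}

\begin{proof}
Write $\Omega$ for dualizing sheaves, and put $\mc L=H^0(\mc X,\Omega_{\mc X/W})$. The model $\mc X$ is regular and has a component of multiplicity one. Hence it is cohomologically flat \cite[9.1.24]{Liu}, and $\mathrm{Pic}^0_{\mc X/W}$ is the identity component of the N\'eron model of $J$ \cite[9.5, Thm.~4]{BLR}. By duality, $\mc L/p\mc L=H^0(\mc X_s,\Omega_{\mc X_s})$, and $\mc L$ is the cotangent space of the N\'eron model. In particular $\mc L$ is stable under $\End(J)$. The hypothesis says that $T$ kills $J[p]$. So $T$ is divisible by $p$ in $\End(J)$, and
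\begin{equation}\label{eq:divisible}
T\mc L\subset p\mc L.
\end{equation}

Let $Z_0^\circ$ be the ordinary locus of $Z_0\cap\mc Y$. The scheme $\mc Y$ is smooth over $W$ along $Z_0^\circ$. The Hecke correspondences are finite \'etale over $\mc Y$ and preserve $Z_0^\circ$. Therefore restriction is an $\mc H$-linear map
$$ \rho:\mc L/p\mc L\to H^0(Z_0^\circ,\Omega^1). $$

We claim that the image of $\rho$ contains $H^0(Z_0,\Omega^1(Z_0\cdot Z_1))$. Let $Z$ be the reduced divisor $Z_0+Z_1$. Since $Z\le\mc X_s$, there is an inclusion $\Omega_Z\subset\Omega_{\mc X_s}$, which is an equality along $Z_0^\circ$. Adjunction gives an exact sequence
$$ 0\to\Omega_{Z_1}\to\Omega_Z\to\Omega^1_{Z_0}(Z_0\cdot Z_1)\to0. $$
The map $H^1(\Omega_{Z_1})\to H^1(\Omega_Z)$ is dual to $H^0(\mc O_Z)\to H^0(\mc O_{Z_1})=\FF$, which is surjective. So it is injective, and the claim follows.

Let $\omega$ be the Hodge bundle. On $Z_0$ there is a section $h$ of $\omega$ which pulls back under $\iota$ to the standard invariant differential of $\mu_p$. It satisfies $h^{p-1}=v_1$, has simple zeros at the supersingular points, and has no other zeros \cite[\S5]{Gro}. For $f\in S_k$, the Kodaira--Spencer isomorphism turns $f/h^{k-2}$ into a differential $\xi_f$ on $Z_0$. Its only poles are at the supersingular points, and they have order less than $k$. By the claim, $\xi_f$ lies in the image of $\rho$.

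The map $f\mapsto\xi_f$ is injective. It is also $\mc H$-linear. Indeed, $h$ is compatible with isogenies of degree prime to $p$, and an isogeny of degree $\ell$ multiplies the Kodaira--Spencer map by $\ell$, which cancels the factor $\ell^{-1}$ in \eqref{eq:hecke}. Now \eqref{eq:divisible} gives $\xi_{Tf}=0$.
\end{proof}

\subsection*{The cohomology of $X$}

The square root appears because $Y$, although defined by a subgroup of order $p^{2r}$, is a quotient of the modular curve of full level $p^r$.

\begin{lemma}\label{lem:betti}
There is an ideal $\mf a\subset\mc H$ of finite index, independent of $r$, such that $\mf a^{4p^{r-2}}$ annihilates $H^1(X(\CC),\FF_p)$.
\end{lemma}

\begin{proof}
A finite $\FF_p[GL_2(\ZZ/p^r)]$-module $M$ defines a local system on $Y_1(N)(\CC)$, by means of the torsor of bases of $E[p^r]$. Let $\Phi(M)$ be its first cohomology group. Isogenies of degree prime to $p$ identify these torsors, so $\mc H$ acts on $\Phi(M)$, naturally in $M$. The functor $\Phi$ is right exact because $Y_1(N)$ is an affine curve. Let $\mf a$ be the annihilator of the finite group $\Phi(\FF_p[GL_2(\ZZ/p^2)])$. By right exactness, $\mf a$ kills $\Phi(M)$ whenever the action on $M$ factors through $GL_2(\ZZ/p^2)$.

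The kernel of $GL_2(\ZZ_p)\to GL_2(\ZZ/p^2)$ is a uniform pro-$p$ group of dimension $4$. The graded ring of its Iwasawa algebra over $\FF_p$ is a polynomial ring on the symbols of $g_1-1,\dots,g_4-1$, where the $g_i$ are generators \cite[Thm.~7.24]{DDMS}. In $GL_2(\ZZ/p^r)$ each $g_i$ has order dividing $p^{r-2}$. So the augmentation ideal $\mf j$ of the image of this kernel satisfies $\mf j^{4p^{r-2}}=0$. The quotients $\mf j^iM/\mf j^{i+1}M$ are $GL_2(\ZZ/p^2)$-modules. Hence $\mf a^{4p^{r-2}}$ kills $\Phi(M)$ for every $M$.

Now send $(E,\alpha,G,\iota)$ to $E'=E/G[p^r]$ with its induced level $N$ structure. The subgroups $E[p^r]/G[p^r]$ and $G/G[p^r]$ of $E'[p^r]$ are cyclic of order $p^r$ and complementary, and they determine $E$ and $G$. Over $\CC$, the datum $\iota$ amounts to a generator of the order $p$ quotient of the second subgroup. Thus $Y(\CC)$ is the covering of $Y_1(N)(\CC)$ associated with a finite $GL_2(\ZZ/p^r)$-set. The construction commutes with isogenies of degree prime to $p$. So $H^1(Y(\CC),\FF_p)$ is isomorphic, as an $\mc H$-module, to some $\Phi(M)$. It contains $H^1(X(\CC),\FF_p)$.
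\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Suppose first that $N\ge5$. Given a weight $k\ge1$, take the least $r\ge2$ with $(p-1)p^{2r-2}\ge k$. Then $p^{r-2}\le\sqrt k$. Lemmas~\ref{lem:lift} and~\ref{lem:betti} give
$$ \mf a^nS_k=0\qquad\text{for } n\ge4\sqrt k. $$

For $N\le4$, choose distinct primes $q_1,q_2\ge5$ not dividing $Np$. Let $\mc H_i\subset\mc H$ be the subring which omits $T_{q_i}$ and $\langle q_i\rangle$. Forms of level $N$ embed $\mc H_i$-linearly in forms of level $Nq_i$. So there are ideals $\mf a_i\subset\mc H_i$ of finite index with the property just displayed. Since $\mc H_1$ and $\mc H_2$ generate $\mc H$, the ideal $\mf a=\mf a_1\mc H+\mf a_2\mc H$ has finite index. It satisfies $\mf a^{2n}S_k=0$ for $n\ge4\sqrt k$.

In both cases $A_k/\mf aA_k$ is a quotient of the fixed finite ring $\mc H/\mf a$. Hence a fixed power of $\mf r$ maps into $\mf aA_k$ for every $k$, and the theorem follows.
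\end{proof}

\section{The module $P$ and polar parts}\label{sec:polar}

The level $N$ is now arbitrary. Let $\GG$ be a formal group of height $2$ over $\FF$, and put $\MS=\Aut(\GG)$. This is the group of units in the maximal order of the quaternion division algebra over $\QQ_p$. The universal deformation of $\GG$ in characteristic $p$ is defined over $\FF[[t]]$. Let $\omega$ now denote its module of invariant differentials. The group $\MS$ acts continuously on $\FF[[t]]$ and on $\omega$. The element $v_1\in\omega^{p-1}$ is invariant and generates $t\omega^{p-1}$.

Fix a negative integer $k_0\equiv a$, and define the modules of polar parts
$$ L_j=t^{-j}\omega^{k_0}/\omega^{k_0},\qquad L=\bigcup_jL_j. $$
The central subgroup $1+p\ZZ_p$ acts trivially on $L$. We put
$$ \overline\MS=\MS/(1+p\ZZ_p),\qquad\Lambda=\FF_p[[\overline\MS]],\qquad\mf n=\mathrm{Ann}_\Lambda(L). $$
The group $\overline\MS$ is $p$-adic analytic of dimension $3$ with simple Lie algebra, and $\Lambda$ is Noetherian. By a \emph{Hecke module} we mean a finitely generated $\Lambda$-module $Q$ with a continuous action of $A$ by $\Lambda$-endomorphisms. For such a module, $Q^*=\Hom_\Lambda(Q,L)$ is an $A$-module.

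\begin{prop}\label{prop:P}
There are a Hecke module $P$ with $\mf nP=0$, an injective $A$-linear map
$$ \pol:S\to P^*, $$
and a constant $c_0$ with the following property. If $k=k_0+j(p-1)$ with $j\ge0$, then $\pol(S_k)$ is a subspace of $\Hom_\Lambda(P,L_j)$ of codimension at most $c_0$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of isomorphism classes of triples $\sigma=(E,\alpha,\eta)$, where $E$ is supersingular over $\FF$ and $\eta:\widehat E\to\GG$ is an isomorphism. It is the union of finitely many $\MS$-orbits $\MS/\Aut(E,\alpha)$. So
$$ P_0=\FF_p[[(1+p\ZZ_p)\backslash\Sigma]] $$
is a finitely generated $\Lambda$-module, and $P_0^*$ is the space of $\MS$-equivariant maps $\Sigma\to L$. The ring $\mc H$ acts on $P_0$ by $\Lambda$-endomorphisms. The operator $\langle\ell\rangle$ multiplies $\alpha$ by $\ell$, and
$$ T_\ell[E,\alpha,\eta]=\ell^{-1}\sum_\phi[E',\phi\alpha,\eta\widehat\phi^{-1}], $$
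with $\phi$ as in \eqref{eq:hecke} and $\widehat\phi$ the induced isomorphism of formal groups.

By the Serre--Tate theorem, $\sigma$ determines a deformation of $(E,\alpha)$ over $\FF[[t]]$ whose formal group is the universal deformation of $\GG$. Evaluating a form $f$ of weight $k=k_0+j(p-1)$ on it gives $f(\sigma)\in\omega^k$. We define
$$ \pol(f)(\sigma)=v_1^{-j}f(\sigma)\in L_j. $$
This is $\MS$-equivariant and does not depend on the choice of $k$. Isogenies of degree prime to $p$ lift to the deformations, so $\pol$ is $\mc H$-linear by \eqref{eq:hecke}.

Suppose that $N\ge5$. Then $\Hom_\Lambda(P_0,L_j)$ is the space of sections of the cokernel of
$$ v_1^j:\omega^{k_0}(-\mathrm{cusps})\to\omega^k(-\mathrm{cusps}) $$
on $X_1(N)_\FF$. Since $k_0<0$, we obtain an exact sequence
$$ 0\to S_k\xrightarrow{\pol}\Hom_\Lambda(P_0,L_j)\to H^1(X_1(N)_\FF,\omega^{k_0}(-\mathrm{cusps})). $$
The last term is finite-dimensional and independent of $j$. For $N\le4$, add a full level $q$ structure, with $q\ge3$ prime to $Np$, and take $GL_2(\ZZ/q)$-invariants in the corresponding sequence. The same conclusion follows.

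Let $\mc A$ be the closure of the image of $\mc H$ in the profinite ring $\End_\Lambda(P_0)$. It acts on each $\Hom_\Lambda(P_0,L_j)$ through a finite quotient, so it surjects onto $A$. Let $\mf k$ be the kernel, and put $P=P_0/(\mf kP_0+\mf nP_0)$. Every $\pol(f)$ factors through $P$, and the proposition follows.
\end{proof}

\subsection*{The $\beta$-family congruences}

The value $\Delta(\sigma)$ modulo $t$ is nonzero, and it takes finitely many values as $\sigma$ runs through $\Sigma$. The ratios of these values are roots of unity. We can therefore choose a positive multiple $e$ of $p^2-1$ such that $B=\Delta^e$ has a value $B(\sigma)$ modulo $t$ which is independent of $\sigma$. Fix $\sigma_0\in\Sigma$ and put
$$ d=12e/(p-1),\qquad u=v_1^{-d}B(\sigma_0)\in\FF((t)). $$
Then $u$ has a pole of order exactly $d$. Raising to the power $ip^s$ gives
\begin{equation}\label{eq:beta}
\bigl(v_1^{-d}B(\sigma)\bigr)^{ip^s}\in u^{ip^s}\bigl(1+t^{p^s}\FF[[t]]\bigr)\qquad(\sigma\in\Sigma,\ i,s\ge0).
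\end{equation}

\begin{remark}
Modulo $v_1$, the form $B$ is a nonzero multiple of $v_2^n$, where $n=12e/(p^2-1)$. So \eqref{eq:beta} is the invariance of $v_2^{inp^s}$ modulo $(p,v_1^{p^s})$, which defines $\beta_{inp^s/p^s}$. For $p\ge5$ this is a case of the congruences of \cite{Beh} and \cite{BL}.
\end{remark}

\begin{lemma}\label{lem:beta}
\leavevmode
\begin{enumerate}
\item If $\lambda\in\Lambda$ and $\lambda\notin\mf n$, then $\dim\lambda L_j$ grows linearly in $j$.
\item If $T\in A$ is nonzero, then $\dim TS_x$ grows linearly in $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{eq:beta} to $\sigma=g\sigma_0$ with $g\in\MS$. It shows that multiplication by $u^{ip^s}$ is an isomorphism of $\Lambda$-modules
$$ \mu_i:L_{p^s}\to L_{(id+1)p^s}/L_{idp^s}. $$
For (1), choose $s$ with $\lambda L_{p^s}\ne0$. Then $\lambda$ is nonzero on each of these subquotients. They do not overlap, and the number of them inside $L_j$ grows linearly.

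For (2), choose $f$ with $Tf\ne0$, and choose $s$ such that $\pol(f)$ takes values in $L_{p^s}$. By \eqref{eq:beta}, $\pol(B^{ip^s}f)$ takes values in $L_{(id+1)p^s}$ and is congruent to $\mu_i\circ\pol(f)$ modulo $L_{idp^s}$. Precomposing with $T$, we find
$$ \pol(T(B^{ip^s}f))\equiv\mu_i\circ\pol(Tf)\not\equiv0\pmod{L_{idp^s}}. $$
The forms $T(B^{ip^s}f)$, for $i\ge0$, thus have polar parts of distinct orders and are linearly independent. The weights of the forms $B^{ip^s}f$ lie in an arithmetic progression.
\end{proof}

\subsection*{The dimension of $A$}

\begin{lemma}\label{lem:noeth}
The ring $A$ is Noetherian.
\end{lemma}

\begin{proof}
Let $\mf b$ be a closed ideal. The space $K[\mf b]$ consists of the $f\in K$ for which $\pol(f)$ vanishes on $\mf bP$. So $\mf bP$ determines $\mf b$, by Lemma~\ref{lem:dual}. Since $P$ is Noetherian, ascending chains of closed ideals stabilize. Finitely generated ideals are closed, so $A$ is Noetherian.
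\end{proof}

Being also profinite, $A$ is a finite product of complete Noetherian local rings with finite residue fields.

Choose an open normal uniform subgroup $\Gamma\subset\overline\MS$, and put $\Lambda_0=\FF_p[[\Gamma]]$. This is a Noetherian domain whose graded ring is a polynomial ring in three variables \cite[Thm.~7.24]{DDMS}. For a finitely generated $\Lambda$-module $Q$, let $\delta(Q)$ be the Krull dimension of its associated graded module over this polynomial ring. We use the standard properties of $\delta$, which follow from the theory of Hilbert polynomials (see \cite[\S5]{AB06}):
\begin{itemize}
\item $\delta(Q)\le3$, with equality if and only if $Q$ has positive rank over $\Lambda_0$;
\item $\delta(Q)\le0$ if and only if $Q$ is finite;
\item $\delta$ does not increase on passing to a subquotient;
\item $\delta(Q/zQ)<\delta(Q)$ if $z$ is an injective endomorphism of $Q\ne0$.
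\end{itemize}

The next lemma is a case of the known incompatibility between $p$-adic analytic groups and linearity in characteristic $p$ (compare \cite{JZ}). We include a proof.

\begin{lemma}\label{lem:rigid}
Let $F$ be a local field of characteristic $p$. Every continuous homomorphism $\rho:\Gamma\to GL_n(F)$ has finite image.
\end{lemma}

\begin{proof}
The $p^r$-th powers in $\Gamma$ form an open normal uniform subgroup $\Gamma_r$. After shrinking $\Gamma$, we may assume that the linear span of $\rho(\Gamma_r)$ is independent of $r$. After enlarging $F$, we may assume that the composition factors of $\rho$ are absolutely irreducible. If each of them has finite image, then an open subgroup acts by unipotent matrices, and so some $\Gamma_r$ acts trivially. We are reduced to the case where every $\rho(\Gamma_r)$ spans $M_n(F)$.

Since $\tr\rho(g^{p^r})=(\tr\rho(g))^{p^r}$, the traces on $\Gamma_r$ lie in the subfield $F^{p^r}$. Choose a basis of $M_n(F)$ inside $\rho(\Gamma_r)$. The trace form is nondegenerate, so every element of $\rho(\Gamma_r)$ has coordinates in $F^{p^r}$. Conjugation by $\rho(g)$, for $g\in\Gamma$, preserves $\rho(\Gamma_r)$. Its characteristic polynomial therefore has coefficients in $F^{p^r}$ for every $r$, hence in a finite field. Its eigenvalues are then roots of unity of order prime to $p$, and they equal $1$ because $g^{p^r}\to1$.

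It follows that $\Gamma_r$ acts by scalars once $p^r\ge n^2$. So $n=1$. Finally, $\Gamma$ has finite abelianization because its Lie algebra is simple.
\end{proof}

\begin{prop}\label{prop:krull}
Let $Q$ be a Hecke module, and let $M$ be a finitely generated $A$-module of Krull dimension $n\ge1$. If there is an $A$-linear injection $M^\vee\to Q^*$, then $\delta(Q)\ge n+1$.
\end{prop}

\begin{proof}
Choose a prime $\mf p$ in the support of $M$ such that $R=A/\mf p$ has dimension $n$. Replacing $M$ by a quotient, we may assume that it is a nonzero torsion-free $R$-module. Then $M^\vee$ lies in $Q^*[\mf p]=(Q/\mf pQ)^*$, so we may assume that $\mf pQ=0$.

The $R$-torsion of $Q$ is a finitely generated $\Lambda$-module, so it is killed by a single nonzero $y\in R$. Since $M^\vee=yM^\vee$, all elements of $M^\vee$ vanish on this torsion. We may therefore assume that $Q$ is torsion-free over $R$. It is nonzero because $M^\vee\ne0$.

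Choose a nonzero $z$ in the maximal ideal of $R$. Then $\delta(Q/zQ)<\delta(Q)$, and
$$ (M/zM)^\vee=M^\vee[z]\subset(Q/zQ)^*. $$
The module $M/zM$ has dimension $n-1$. If $n\ge2$, we conclude by induction.

Let $n=1$, and suppose that $\delta(Q)\le1$. Then $Q/zQ$ is finite. By the topological Nakayama lemma, $Q$ is a finitely generated $\FF_p[[z]]$-module. It is torsion-free and nonzero, hence free and infinite. By Lemma~\ref{lem:rigid}, $\Gamma$ acts on it through a finite quotient. But $Q$ is finitely generated over $\Lambda_0$, so it is finite. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:dim}
For every associated prime $\mf p$ of $A$, the ring $A/\mf p$ has dimension $2$. In particular $A$ has no embedded primes.
\end{thm}

\begin{proof}
Since $A^\vee=K$ embeds in $P^*$ and $\delta(P)\le3$, Proposition~\ref{prop:krull} gives $\dim A\le2$.

Let $\mf p$ be the annihilator of $T\in A$. By Lemmas~\ref{lem:beta}(2) and~\ref{lem:deplete}, the dimension of $(TA+I_x)/I_x$ grows linearly. By Theorem~\ref{thm:upper}, this module is a quotient of $TA/\mf r^nTA$ with $n=\lceil C_1\sqrt x\,\rceil$. So the Hilbert--Samuel function of $TA\cong A/\mf p$ grows at least quadratically.
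\end{proof}

\section{The relation between $w$ and $\nil$}\label{sec:relation}

\begin{thm}\label{thm:main}
Let $p$ be a prime and let $N\ge1$ be prime to $p$. There are constants $c,C>0$, depending only on $p$ and $N$, such that
$$ \mf r^{\lceil C\sqrt x\,\rceil}\subset I_x\subset\mf r^{\lfloor c\sqrt x\rfloor}\qquad\text{for all }x>0. $$
Consequently, after increasing $C$, every nonzero $f\in S$ with $Uf=0$ satisfies
$$ c\sqrt{w(f)}\le\nil(f)\le C\sqrt{w(f)}. $$
\end{thm}

The proof occupies the rest of this section. We first record what the theorem says about forms outside $K$.

\begin{cor}\label{cor:all}
Let $f\in S$ be nonzero, and put $f_i=(1-VU)U^if$. Then $\nil(f)$ lies between $c\max\sqrt{w(f_i)}$ and $C\max\sqrt{w(f_i)}$, where the maxima are over the nonzero $f_i$. If $p\nmid w(f)$, then $\nil(f)\ge c\sqrt{w(f)}$.
\end{cor}

\begin{proof}
By \eqref{eq:decomp}, an element of $A$ kills $f$ if and only if it kills every $f_i$. So $\nil(f)=\max\nil(f_i)$. If $p\nmid w(f)$, then
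$$ w(f)+p+1=w(\theta f)=w(\theta f_0)\le w(f_0)+p+1, $$
and so $w(f_0)\ge w(f)$.
\end{proof}

The idea behind the inclusion $I_x\subset\mf r^{\lfloor c\sqrt x\rfloor}$ is a count. If $I_x$ contained an element of small order, then Theorem~\ref{thm:upper} would leave too few forms of weight $x$. As $A$ need not be reduced, the count must be made on every two-dimensional subquotient of $A$.

\begin{prop}\label{prop:density}
Let $\mf b\subset\mf c$ be ideals of $A$ such that the module $\mf c/\mf b$ has Krull dimension $2$. Then $\dim_{\FF_p}(\mf c+I_x)/(\mf b+I_x)$ grows linearly.
\end{prop}

\begin{proof}
Choose $T\in\mf c$ such that $M=(TA+\mf b)/\mf b$ has dimension $2$, and put $Q=P/\mf bP$. The map $\pol$ embeds $K[\mf b]$ in $Q^*$. The composite $K[\mf b]\to Q^*\to(TQ)^*$ has kernel $K[TA+\mf b]$, so its image is isomorphic to $M^\vee$. By Proposition~\ref{prop:krull}, $TQ$ has positive rank over $\Lambda_0$.

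Over the skew field of fractions of $\Lambda_0$, choose a linear functional on $Q$ which is nonzero on $TQ$. Clearing denominators on the right gives a $\Lambda_0$-linear map $\psi_0:Q\to\Lambda_0$ with $\psi_0(TQ)\ne0$. Then
$$ \psi(y)=\sum_{g\in\Gamma\backslash\overline\MS}g^{-1}\psi_0(gy) $$
defines a $\Lambda$-linear map $\psi:Q\to\Lambda$. The left ideal $\mf l=\psi(TQ)$ is nonzero, and $\mf n\mf l=0$ because $\mf nP=0$.

A finite normal subgroup of $\overline\MS$ acts trivially on the Lie algebra. It therefore lies in the image $\FF_p^\times$ of the center of $\MS$, and its order is prime to $p$. By a theorem of Ardakov and Brown \cite[Thm.~B]{AB07}, the Iwasawa algebra over $\FF_p$ of a compact $p$-adic analytic group with this property is semiprime. Hence $\mf l^2\ne0$, and so there is an element $\lambda\in\mf l$ outside $\mf n$.

Let $k=k_0+j(p-1)$. Each $v\in L_j$ gives a homomorphism
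$$ \psi_v:P\to Q\to L_j,\qquad y\mapsto\psi(y)v, $$
which is killed by $\mf b$. By Proposition~\ref{prop:P}, for $v$ in a subspace of codimension at most $c_0$ we have $\psi_v=\pol(f_v)$ with $f_v\in S_k[\mf b]$. If $Tf_v=0$, then $\mf lv=0$, and in particular $\lambda v=0$. Therefore
$$ \dim T(S_k[\mf b])\ge\dim\lambda L_j-c_0. $$
The right side grows linearly by Lemma~\ref{lem:beta}(1). Now apply Lemma~\ref{lem:deplete}.
\end{proof}

For the opposite estimate we use Rees's form of Izumi's theorem \cite{Rees}, \cite{HS}. It says that if $(R,\mf m)$ is a complete Noetherian local domain and $\nu$ is a divisorial valuation centered at $\mf m$, then there is a constant $C_\nu$ such that $\nu(g)\le C_\nu b$ for all $g\in R$ outside $\mf m^b$.

\begin{lemma}\label{lem:izumi}
Let $(R,\mf m)$ be a complete Noetherian local domain of dimension $2$ and characteristic $p$, with finite residue field. There is a constant $C_R$ such that
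$$ \dim_{\FF_p}R/(gR+\mf m^n)\le C_R\,bn $$
for all $b,n\ge1$ and all $g\in R$ outside $\mf m^b$.
\end{lemma}

\begin{proof}
By Cohen's theorem, $R$ is finite over a subring $R_0=\FF_p[[y,z]]$. Let $\mf m_0$ be the maximal ideal of $R_0$ and $\nu_0$ the $\mf m_0$-adic valuation. The norm $g_0$ of $g$ is a nonzero element of $R_0\cap gR$. The finitely many extensions $\nu$ of $\nu_0$ to $R$ are divisorial and centered at $\mf m$, and $\nu_0(g_0)$ is a fixed linear combination of the numbers $\nu(g)$. By Izumi's theorem, $\nu_0(g_0)=O(b)$. The ring $R_0/(g_0R_0+\mf m_0^n)$ has dimension at most $\nu_0(g_0)n$ over $\FF_p$, and $R/(gR+\mf m^n)$ is generated over it by a bounded number of elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first inclusion and the upper bound for $\nil(f)$ follow from Theorem~\ref{thm:upper}. The lower bound follows from the second inclusion. Indeed, if $\nil(f)=n$ and $x=(n/c)^2$, then $I_x$ kills $f$, so $f\in K_x$ by Lemma~\ref{lem:dual}.

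We prove the second inclusion. By Theorem~\ref{thm:dim}, the total ring of fractions of $A$ is Artinian. Intersecting a composition series of that ring with $A$, we obtain ideals
$$ 0=\mf c_0\subset\mf c_1\subset\dots\subset\mf c_h=A. $$
Each quotient $M_i=\mf c_i/\mf c_{i-1}$ is isomorphic to a nonzero ideal in a two-dimensional domain $R_i=A/\mf p_i$, and we identify it with that ideal. The ring $R_i$ is local, and its maximal ideal $\mf m_i$ is the image of $\mf r$.

We show by induction on $i$ that there is $\epsilon_i>0$ with
\begin{equation}\label{eq:induct}
I_x\cap\mf c_i\subset\mf r^{\lfloor\epsilon_i\sqrt x\rfloor}\qquad\text{for all }x>0.
\end{equation}
The case $i=0$ is trivial. For the inductive step it suffices to treat large $x$, since we may decrease $\epsilon_i$. Fix a small $\epsilon$ with $0<\epsilon\le C_1$, and put
$$ b=\lfloor\epsilon\sqrt x\rfloor,\qquad n=\lceil C_1\sqrt x\,\rceil. $$
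Let $g\in I_x\cap\mf c_i$, with image $\bar g\in M_i$.

We claim that $\bar g\in\mf m_i^bM_i$. Suppose not. By the Artin--Rees lemma, $\bar g\notin\mf m_i^{b+l}$, where $l$ depends only on $M_i$. The module $(\mf c_i+I_x)/(\mf c_{i-1}+I_x)$ is a quotient of $M_i$. The kernel contains $\bar gM_i\subset R_i\bar g$, because $g\in I_x$, and it contains $\mf m_i^nM_i$, by Theorem~\ref{thm:upper}. So Lemma~\ref{lem:izumi} gives
$$ \dim_{\FF_p}(\mf c_i+I_x)/(\mf c_{i-1}+I_x)\le C'(b+l)n, $$
where $C'$ depends only on $M_i$. For large $x$ the right side is at most $2C'C_1\epsilon x$. If $\epsilon$ is small enough, this contradicts Proposition~\ref{prop:density}. The claim is proved.

We can thus write $g=g'+g''$ with $g'\in\mf r^b\mf c_i$ and $g''\in\mf c_{i-1}$. Put $x'=(b/C_1)^2$, so that $x'\le x$. Then $g\in I_{x'}$, and $g'\in I_{x'}$ by Theorem~\ref{thm:upper}. Hence $g''\in I_{x'}\cap\mf c_{i-1}$, and by induction $g''\in\mf r^{\lfloor\epsilon_{i-1}b/C_1\rfloor}$. Since $g'\in\mf r^b$, this proves \eqref{eq:induct}. The case $i=h$ is the required inclusion.
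\end{proof}

\section{Examples in level one}\label{sec:examples}

We now take $N=1$ and consider the forms $\Delta^n$. As $\Delta$ does not vanish at the supersingular points, $w(\Delta^n)=12n$.

\begin{cor}\label{cor:delta}
For every prime $p$ there are constants $c,C>0$ such that
$$ c\sqrt{n'}\le\nil(\Delta^n)\le C\sqrt{n'}\qquad(n\ge1), $$
where $n'$ is the prime-to-$p$ part of $n$.
\end{cor}

\begin{proof}
The operator $V$ is injective and commutes with $A$, and $V\Delta^n=\Delta^{pn}$. So we may assume $p\nmid n$. For $p\le3$, the $q$-expansion of $\Delta$ is supported on exponents congruent to $1$ modulo $p$. Hence $U\Delta^n=0$, and Theorem~\ref{thm:main} applies. For $p\ge5$ the filtration $12n$ is prime to $p$, and we use Theorem~\ref{thm:upper} and Corollary~\ref{cor:all}.
\end{proof}

Let $p\in\{3,5,7\}$. Put $T'_\ell=T_\ell$ if $\ell\equiv-1$ modulo $p$, and $T'_\ell=T_\ell-2$ if $\ell\equiv1$. By results of Serre and Tate, these operators are locally nilpotent on $\FF_p[\Delta]$ (see \cite[Thm.~1.1]{BS}). They therefore lie in $\mf r$, and we obtain the following.

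\begin{cor}\label{cor:small}
For $p\in\{3,5,7\}$ there is a constant $C$ such that every product of at least $C\sqrt n$ operators $T'_\ell$ annihilates $\Delta^n$ modulo $p$.
\end{cor}

This proves the bounds suggested by the computations in \cite{Med} and \cite{BS}, uniformly in $\ell$. The exponent $\frac12$ replaces each of the following exponents from \cite{MedThesis}, as tabulated in \cite{BS}.
\begin{center}
\begin{tabular}{c|ccccc}
$(p,\ell)$ & $(3,2)$ & $(3,7)$ & $(5,11)$ & $(5,19)$ & $(7,13)$, $(7,29)$\\
\hline
exponent & $\log_32$ & $\log_96$ & $\log_{25}21$ & $\log_{25}23$ & $\log_{49}47$
\end{tabular}
\end{center}
For $p=3$, the ideal $\mf r$ is generated by $T_2$ and $T_7'$ \cite{Med}. By Corollary~\ref{cor:delta}, the larger of their two nilpotence indices on $\Delta^n$ is comparable to $\sqrt n$ for every $n$ prime to $3$.

\begin{remark}
Unlike Nicolas and Serre, we do not obtain an exact formula for $\nil(\Delta^n)$, and our constant $c$ is not explicit.
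\end{remark}

\begin{thebibliography}{DDMS}

\bibitem[AB1]{AB06} K.~Ardakov and K.~A.~Brown, \emph{Ring-theoretic properties of Iwasawa algebras: a survey}, Doc. Math., Extra Vol. Coates (2006).

\bibitem[AB2]{AB07} K.~Ardakov and K.~A.~Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem[Beh]{Beh} M.~Behrens, \emph{Congruences between modular forms given by the divided $\beta$ family in homotopy theory}, Geom. Topol. \textbf{13} (2009).

\bibitem[BL]{BL} M.~Behrens and G.~Laures, \emph{$\beta$-family congruences and the $f$-invariant}, Geom. Topol. Monogr. \textbf{16} (2009).

\bibitem[BK]{BK} J.~Bella\"iche and C.~Khare, \emph{Level 1 Hecke algebras of modular forms modulo $p$}, Compos. Math. \textbf{151} (2015).

\bibitem[BLR]{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

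\bibitem[BS]{BS} M.~Boylan and Swati, \emph{Indices of nilpotency in certain spaces of modular forms}, Acta Arith.; arXiv:2410.24182.

\bibitem[Deo]{Deo} S.~V.~Deo, \emph{Structure of Hecke algebras of modular forms modulo $p$}, Algebra Number Theory \textbf{11} (2017).

\bibitem[DDMS]{DDMS} J.~D.~Dixon, M.~P.~F.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[GN]{GN} T.~Gee and J.~Newton, \emph{Patching and the completed homology of locally symmetric spaces}, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem[Gro]{Gro} B.~H.~Gross, \emph{A tameness criterion for Galois representations associated to modular forms (mod $p$)}, Duke Math. J. \textbf{61} (1990).

\bibitem[How]{Howe} S.~Howe, \emph{The $p$-adic Jacquet--Langlands correspondence and a question of Serre}, Compos. Math. \textbf{158} (2022).

\bibitem[HS]{HS} R.~H\"ubl and I.~Swanson, \emph{Discrete valuations centered on local domains}, J. Pure Appl. Algebra \textbf{161} (2001).

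\bibitem[JZ]{JZ} A.~Jaikin-Zapirain, \emph{On linear just infinite pro-$p$ groups}, J. Algebra \textbf{255} (2002).

\bibitem[Ka1]{Katz73} N.~M.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. \textbf{350}, Springer, 1973.

\bibitem[Ka2]{Katz77} N.~M.~Katz, \emph{A result on modular forms in characteristic $p$}, Lecture Notes in Math. \textbf{601}, Springer, 1977.

\bibitem[KM]{KM} N.~M.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Stud. \textbf{108}, Princeton Univ. Press, 1985.

\bibitem[Liu]{Liu} Q.~Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford Univ. Press, 2002.

\bibitem[Me1]{MedThesis} A.~Medvedovsky, \emph{Lower bounds on dimensions of mod-$p$ Hecke algebras: the nilpotence method}, Ph.D. thesis, Brandeis University, 2015.

\bibitem[Me2]{Med} A.~Medvedovsky, \emph{Nilpotence order growth of recursion operators in characteristic $p$}, Algebra Number Theory \textbf{12} (2018), 693--722.

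\bibitem[MRW]{MRW} H.~R.~Miller, D.~C.~Ravenel and W.~S.~Wilson, \emph{Periodic phenomena in the Adams--Novikov spectral sequence}, Ann. of Math. \textbf{106} (1977).

\bibitem[NS1]{NS1} J.-L.~Nicolas and J-P.~Serre, \emph{Formes modulaires modulo $2$: l'ordre de nilpotence des op\'erateurs de Hecke}, C. R. Math. Acad. Sci. Paris \textbf{350} (2012).

\bibitem[NS2]{NS2} J.-L.~Nicolas and J-P.~Serre, \emph{Formes modulaires modulo $2$: structure de l'alg\`ebre de Hecke}, C. R. Math. Acad. Sci. Paris \textbf{350} (2012).

\bibitem[OAI]{OAI} OpenAI, \emph{The dimension of the two-adic Hecke algebra at odd level}, preprint, 2026, github.com/openai/math.

\bibitem[Pan]{Pan} L.~Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. \textbf{35} (2022).

\bibitem[Ree]{Rees} D.~Rees, \emph{Izumi's theorem}, Commutative algebra (Berkeley, 1987), Springer, 1989.

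\bibitem[Rus]{Rus} N.~Rustom, \emph{Filtrations of dc-weak eigenforms}, arXiv:1603.02884.

\bibitem[Se1]{Ser73} J-P.~Serre, \emph{Formes modulaires et fonctions z\^eta $p$-adiques}, Lecture Notes in Math. \textbf{350}, Springer, 1973.

\bibitem[Se2]{Ser96} J-P.~Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. \textbf{95} (1996).

\bibitem[TO]{TO} J.~Tate and F.~Oort, \emph{Group schemes of prime order}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{3} (1970).

\bibitem[Tru]{Tru} N.~X.~Truong, \emph{On mod $p$ Hecke algebras of abstract $p$-adic automorphic forms}, arXiv:2611.11142.

\bibitem[Zha]{Zha} X.~Zhang, \emph{Modular points and dimensions of Eisenstein deformation spaces}, arXiv:2512.21249.

\end{thebibliography}

\end{document}
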